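\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\LL}{\mathcal{L}}
\begin{document}

\begin{center}
{\Large Uniqueness and point dynamics for measure valued solutions of the 2D Keller-Segel system.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

This paper deals with the continuation beyond blow-up of the solutions of
\begin{align}
\partial_tu-\Delta u+\nabla\cdot(u\nabla v)&=0\ \text{ in }\Omega, &\partial_\nu u|_{\partial\Omega}&=0,\label{ks1}\\
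-\Delta v&=u-\bar u\ \text{ in }\Omega, &\partial_\nu v|_{\partial\Omega}&=0,\label{ks2}\\
u(\cdot,0)&=u_0 .\label{ks3}
\end{align}
Here $\Omega\subset\R^2$ is a bounded domain of class $C^4$, $u_0\geq0$ is bounded, $M=\int_\Omega u_0>0$ and $\bar u=M/|\Omega|$. Solutions may blow up in finite time (cf. \cite{JL}), and they then develop finitely many Dirac masses (cf. \cite{SS}).

A continuation can be sought as the limit of globally solvable approximations. Vel\'azquez \cite{V1}, \cite{V2} found by matched asymptotics that such a limit should consist of a density coupled to moving point masses, and he solved the resulting system locally in time, in the absence of collisions and of new singularities. Dolbeault and Schmeiser \cite{DS}, using the theory of Poupaud \cite{Po}, obtained global limits along subsequences. Their limit equation contains an unknown defect measure. They derived a point dynamics from it under the assumption that the trajectories and the density are smooth.

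The closest work to ours is that of Luckhaus, Sugiyama and Vel\'azquez \cite{LSV}, who treat two regularizations of (\ref{ks1})-(\ref{ks3}). They prove convergence along subsequences to measures that have, for almost every time, a smooth part and finitely many atoms. Their weak formulation involves auxiliary measures in the interior and at the boundary, of which the total masses are identified. They infer that the two regularizations cannot give the same evolution if an atom of mass larger than $8\pi$ is present.

None of these papers yields a closed problem with a unique global solution. Rigorous results are available for radial solutions \cite{Bi}, for initial measures whose atoms are smaller than $8\pi$ \cite{BM}, and for sequences of classical solutions \cite{CLW}. The lack of a theory valid through blow-up and collisions is pointed out in the survey \cite{Bl}, and the existence of a well-posed notion of solution after blow-up is described as open in the recent paper \cite{Ta}. Both discuss the problem in the plane.

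We settle this question for (\ref{ks1})-(\ref{ks3}), with no restriction on the mass, on the symmetry of the data or on the position of the singularities. We give a weak formulation without auxiliary measures and prove that it has exactly one global solution. This solution is the limit of the whole family given by the second regularization of \cite{LSV}. Apart from finitely many times it obeys the point dynamics predicted in \cite{DS}, completed by a self-interaction term due to the boundary. We also show that the two regularizations of \cite{LSV} always separate at the blow-up time. We do not prove that the first of them has a unique limit, and the fast oscillations discussed for it in \cite[Section 10]{LSV} are not excluded here.

The paper is organized as follows. The results are stated in Section 2. Section 3 puts interior and boundary points in a common local form. Section 4 contains the uniform estimates, and in Section 5 we pass to the limit and remove the defect measure. Section 6 shows that a Dirac mass can neither dissolve nor split. Its self-interaction is computed in Section 7, and the density near it is studied in Section 8. Uniqueness is proved in Section 9. Section 10 counts the singular times and compares the two regularizations.

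\section{The regularized problems. Statement of the results.}

Fix $m>1$, put $p(u)=u+\e u^m$, and let $u^\e$ solve
\begin{equation}\label{reg}
\partial_tu-\Delta p(u)+\nabla\cdot(u\nabla v)=0\ \text{ in }\Omega,\qquad\partial_\nu u|_{\partial\Omega}=0,
\end{equation}
together with (\ref{ks2}), (\ref{ks3}). For $m=7/6$ this is the second regularization of \cite{LSV}. The function $u^\e$ is positive and classical for $t>0$. It is global for small $\e$, for instance by Proposition \ref{press} below. The first regularization of \cite{LSV} is
\begin{equation}\label{reg1}
\partial_tu-\Delta u+\nabla\cdot(f_\e(u)\nabla v)=0,\qquad-\Delta v=f_\e(u)-\frac1{|\Omega|}\int_\Omega f_\e(u),
\end{equation}
with Neumann conditions and $f_\e(u)=\int_0^u\min\{1,(\e^{-1}-s)_+\}\,ds$.

Let $G$ be the symmetric Neumann Green's function with zero mean. We define the self-induced field
\[
\mathcal R(x)=\begin{cases}\nabla_x\big(G(x,y)+\frac1{2\pi}\log|x-y|\big)\big|_{y=x},&x\in\Omega,\\[3pt]
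\nabla_x^{\rm tan}\big(G(x,y)+\frac1{\pi}\log|x-y|\big)\big|_{y=x},&x\in\partial\Omega.\end{cases}
\]
In the second line both points vary in $\partial\Omega$ and the gradient is tangential.

\begin{definition}\label{def}
A measure valued solution of (\ref{ks1})-(\ref{ks3}) is a weakly continuous family $(\mu_t)_{t\ge0}$ of nonnegative measures on $\bar\Omega$, with $\mu_0=u_0\,dx$, such that:

(a) For every $t$, $\mu_t=u(\cdot,t)\,dx+\sum_{x\in S_t}\alpha(x,t)\delta_x$, where $S_t$ is finite, $\alpha\ge8\pi$ in $\Omega$ and $\alpha\ge4\pi$ on $\partial\Omega$. The function $u$ is locally bounded in $\bar\Omega\times[0,\infty)$ outside the closed set $S=\{(x,t):x\in S_t\}$.

(b) For every $\psi\in C^2(\bar\Omega)$ with $\partial_\nu\psi=0$ we have, in distributions in $t$,
\begin{align}
\frac d{dt}\int\psi\,d\mu_t={}&\int u\,\Delta\psi\,dx+\sum_{x\in S_t}\alpha(x,t)^2\,\nabla\psi(x)\cdot\mathcal R(x)\label{weak}\\
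&+\frac12\iint_{x\neq y}\big[\nabla\psi(x)\cdot\nabla_xG+\nabla\psi(y)\cdot\nabla_yG\big]\,d\mu_t(x)\,d\mu_t(y).\nonumber
\end{align}
\end{definition}

\begin{theorem}\label{T1}
Problem (\ref{ks1})-(\ref{ks3}) has exactly one measure valued solution $\mu$. For every $m>1$, $u^\e(\cdot,t)\,dx\rightharpoonup\mu_t$ as $\e\to0$, locally uniformly in $t\geq0$. If a sequence of initial data converges to $u_0$ weakly-$*$ in $L^\infty(\Omega)$, the corresponding solutions converge to $\mu$ in the same sense.
\end{theorem}

\begin{theorem}\label{T2}
There are times $0=T_0<T_1<\dots<T_k<T_{k+1}=\infty$, with $k\geq0$ bounded in terms of $M$ and $\Omega$, such that in each interval $(T_i,T_{i+1})$
\[
\mu_t=u(\cdot,t)\,dx+\sum_j\alpha_j(t)\delta_{\xi_j(t)}
\]
with the following properties. The function $u$ is positive and continuous on $\bar\Omega\times(T_i,T_{i+1})$, including the points $\xi_j(t)$. The functions $\alpha_j,\xi_j$ are of class $C^1$. Each curve stays either in $\Omega$, with $\alpha_j>8\pi$, or in $\partial\Omega$, with $\alpha_j>4\pi$. Outside these disjoint curves $u$ solves (\ref{ks1}) classically with $v=\int G(\cdot,y)\,d\mu_t(y)$, and
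\begin{align}
\dot\alpha_j&=\alpha_j\,u(\xi_j,t),\label{odea}\\
\dot\xi_j&=\int_\Omega\nabla_xG(\xi_j,y)u(y,t)\,dy+\sum_{l\ne j}\alpha_l\nabla_xG(\xi_j,\xi_l)+\alpha_j\mathcal R(\xi_j).\label{odex}
\end{align}
If $k\ge1$, then $T_1$ is the blow-up time and $S_t\neq\emptyset$ for all $t\ge T_1$.
\end{theorem}

\begin{corollary}\label{C}
Suppose that the classical solution blows up at $T_1<\infty$. Then no subsequential limit of the solutions of (\ref{reg1}) coincides with $\mu$ on any open subinterval of $(T_1,\infty)$.
\end{corollary}

Unless otherwise stated, $C$ and $c$ are positive constants depending only on $\Omega$, $m$ and an upper bound for $M$. We use the standard local estimates for linear parabolic equations (boundedness, H\"older continuity, Harnack, $W^{2,p}$ and Schauder), as in \cite{LSU}.

\section{A local form of the Green's function and of the weak formulation.}

We fix finitely many charts $\Phi$ of two kinds. An interior chart is a similarity mapping $\bar B_2$ into $\Omega$. A boundary chart is a conformal map of class $C^3$ from the closed upper half of $B_2$ into $\bar\Omega$, which sends the axis $\{x_2=0\}$ into $\partial\Omega$ and the remaining points into $\Omega$. Such maps exist by the Kellogg-Warschawski theorem \cite[Theorem 3.6]{Pom}. We extend them evenly in $x_2$. We arrange that the sets $\Phi(B_{1/2})$ cover $\bar\Omega$ and that
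\[
g:=|\Phi'|^2\le1,\qquad A:=1/g .
\]
These functions are Lipschitz, and they are $C^2$ in each closed half disc. On the axis, $\nabla A$ stands for $(\partial_1A,0)$.

Functions are pulled back by $\Phi$ without change of name. Given a measure $\mu$ on $\bar\Omega$, we pull it back, add its mirror image if the chart is a boundary one, and multiply by a fixed radial cutoff that equals one on $B_{3/2}$ and is supported in $B_2$. Call the result $\tilde\mu$. In $B_{3/2}$ a density $u$ becomes $gu$, and the mass of a boundary atom is doubled. Thus the threshold in Definition \ref{def} is $8\pi$ in every chart.

Let $N(x)=-\frac1{2\pi}\log|x|$ and $K(x,y)=G(\Phi(x),y)-(N*\tilde\delta_y)(x)$. By conformal invariance and reflection, $\Delta_xK=g/|\Omega|$ in $B_{3/2}$. Both terms in $K$ are Lipschitz functions of $y\in\bar\Omega$ with values in $L^1$. Hence $y\mapsto K(\cdot,y)$ is Lipschitz with values in $C^2(\bar B_1)$, and
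\begin{equation}\label{vh}
v=N*\tilde\mu+h\ \text{ in }B_1,\qquad h=\int K(\cdot,y)\,d\mu(y),\qquad\|h\|_{C^2(\bar B_1)}\le C .
\end{equation}
From now on we omit the tilde. Statements involving balls refer to a chart, and the balls are tacitly contained in $B_{3/4}$.

For a Lipschitz vector field $X$ supported in $B_1$, put
\begin{gather*}
q_X(x,y)=-\frac{(X(x)-X(y))\cdot(x-y)}{4\pi|x-y|^2},\\
\Q_\mu(X)=\iint_{x\ne y}q_X\,d\mu\,d\mu+\int X\cdot\nabla h\,d\mu .
\end{gather*}
In a chart (\ref{reg}) reads $g\partial_tu+\nabla\cdot J=0$, with $J=-\nabla p(u)+u\nabla v$. Let $\mu^\e_t$ be the measure associated to $u^\e(\cdot,t)$ and let $a=1+\e(u^\e)^{m-1}$. The symmetrization argument of \cite{SS} gives, for Lipschitz $Y$ supported in $B_1$,
\begin{equation}\label{flux}
\int J\cdot Y\,dx=\int aA\,(\nabla\cdot Y)\,d\mu_t^\e+\Q_{\mu^\e_t}(AY).
\end{equation}
For $Y=\nabla\psi$ this is the derivative of $\int\psi\,d\mu_t^\e$.

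\begin{lemma}\label{loc}
If (a) holds, then (\ref{weak}) is equivalent to the validity, in every chart and for all $\psi\in C^2_c(B_1)$, of
\begin{equation}\label{lw}
\frac d{dt}\int\psi\,d\mu_t=\int u\,\Delta\psi\,dx+\Q_{\mu_t}(A\nabla\psi)+\sum_{x\in S_t}\alpha\,b\cdot\nabla\psi
\end{equation}
with
\begin{equation}\label{b}
b=-\frac{\alpha}{8\pi}\nabla A .
\end{equation}
\end{lemma}

\begin{proof}
A partition of unity satisfying the Neumann condition reduces (\ref{weak}) to test functions supported in one chart. For an interior chart the claim is immediate from (\ref{vh}).

In a boundary chart the Neumann test functions are the even ones, and odd functions contribute zero to every term of (\ref{lw}). For $x,y$ in the upper half of $B_1$, with $y^*$ the mirror image of $y$,
\begin{gather*}
G(\Phi x,\Phi y)=N(x-y)+N(x-y^*)+K(x,\Phi y),\\
\log|\Phi x-\Phi y|=\log|x-y|+\tfrac14\log\big(g(x)g(y)\big)+O(|x-y|^2).
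\end{gather*}
So, as a gradient in the chart, $\mathcal R$ equals $\nabla N(x-x^*)+\nabla_xK+\frac1{8\pi}\nabla\log g$ off the axis and $\nabla_xK+\frac1{4\pi}\nabla\log g$ on it. Now multiply (\ref{weak}) by two. The terms with $N$ and $K$ give $\Q_{\mu_t}(A\nabla\psi)$. Since $A\nabla\log g=-\nabla A$ and boundary masses are doubled, the remaining terms give (\ref{b}) in both cases.
\end{proof}

We call a weakly continuous family with $\mu_0=u_0\,dx$ \emph{admissible} if it satisfies (a) and, in every chart, (\ref{lw}) for some Borel function $b$ with $|b|\le C$. By approximation (\ref{lw}) then holds for $\psi\in C^{1,1}_c(B_1)$. Outside $S$, and for $t>0$, $u$ is a classical solution of
\begin{equation}\label{nd}
\LL u=gu(u-\bar u),\qquad\LL:=g\partial_t-\Delta+\nabla v\cdot\nabla .
\end{equation}

\section{Local mass change estimates and a regularity criterion.}

In this Section $u$ is either $u^\e$ or the density of an admissible family. In the latter case we set $\e=0$. The maximum principle gives
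\begin{equation}\label{mp}
\begin{gathered}
u^\e\le2\|u_0\|_\infty\ \text{ for }t\le(2\|u_0\|_\infty)^{-1},\\
\min u^\e(\cdot,t)\ge e^{-\bar u(t-s)}\min u^\e(\cdot,s)\ \text{ for }t\geq s>0.
\end{gathered}
\end{equation}

\begin{lemma}\label{peak}
There is $c_*\in(0,1)$ with the following property. Let $L=u(x_1,t_1)>0$ and $\ell^2=p'(L)/L$. If there are no atoms and $u\le4L$ in $B_{2\ell}(x_1)\times[t_1-1/L,t_1]$, then $\mu_t(B_\ell(x_1))\ge c_*p'(L)$ for some $t\in[t_1-1/L,t_1]$.
\end{lemma}

\begin{proof}
The function $w(y,s)=L^{-1}u(x_1+\ell y,t_1+s/L)$ satisfies
\[
g\partial_sw\le\nabla\cdot\Big(\frac{p'(Lw)}{p'(L)}\nabla w\Big)-B\cdot\nabla w+gw^2\quad\text{in }Q=B_1\times(-1,0],
\]
where $B=\nabla_xv/(L\ell)$. By (\ref{vh}), $|\nabla_xv|\le C(L\ell+1/\ell)$, so $|B|\le C$. On $\{w\ge1/2\}$ the diffusion coefficient lies between $2^{1-m}$ and $4^{m-1}$. Hence $(w-1/2)_+$ is a subsolution of a uniformly parabolic equation with bounded drift and source $C1_{\{w>1/2\}}$. The local boundedness estimate gives
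\[
\tfrac12\le C\big(\|w\|_{L^2(Q)}+|Q\cap\{w>1/2\}|^{1/3}\big).
\]
Since $w\le4$, we get $\iint_Qw\ge c$. It remains to note that $L\ell^2=p'(L)$.
\end{proof}

\begin{proposition}\label{press}
There is $\Lambda$ such that $p'(u^\e)\le\Lambda$ for all small $\e$. In particular $1\le a\le\Lambda$ and $u^\e\le C\e^{-1/(m-1)}$.
\end{proposition}

\begin{proof}
Take $\Lambda=2+2M/c_*$ and define $L$ by $p'(L)=\Lambda$. As $\e\to0$ we have $L\to\infty$ and $\Lambda/L\to0$. Suppose that $\max u^\e$ reaches $L$ for the first time at $t_1$. Then $t_1>1/L$ by (\ref{mp}), and Lemma \ref{peak} gives a ball of mass larger than $2M$. This is impossible.
\end{proof}

By (\ref{flux}) and (\ref{lw}), both kinds of solutions therefore satisfy
\begin{equation}\label{lip}
\Big|\frac d{dt}\int\psi\,d\mu_t\Big|\le C\big(\|\nabla^2\psi\|_\infty+\|\nabla\psi\|_\infty\big),
\end{equation}
and hence
\begin{equation}\label{ball}
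\mu_t(B_{r/2}(z))\le\mu_s(B_r(z))+C|t-s|/r^2 .
\end{equation}
We will use the following consequence. Any sequence of parabolic rescalings at scales tending to zero has a subsequence that converges vaguely, locally uniformly in time. The limit is a continuous family of finite measures on $\R^2$, and its total mass is constant in time, by (\ref{ball}) with large radii.

The next result is the regularity criterion of \cite{SS} and \cite[Section 6]{LSV}, in scale invariant form and with the optimal threshold.

\begin{proposition}\label{crit}
For each $\delta>0$ there is $\lambda_0>0$, independent of $\e$, such that the following holds. If $r^2\le t_1$ and $\mu_{t_1}(B_r(z))\le8\pi-\delta$, then there are no atoms and $u\le(\lambda_0r)^{-2}$ in $B_{\lambda_0r}(z)\times\{|t-t_1|\le\lambda_0^2r^2\}$.
\end{proposition}

\begin{proof}
Suppose first that $\mu_{t_1}(B_r(z))\le c_*/4$. By (\ref{ball}) there is $\varrho=cr$ such that $\mu_t(B_{2\varrho}(z))\le c_*/2$ for $|t-t_1|\le2\varrho^2$. In particular there are no atoms there. We use the customary choice of a weighted maximum. Put $t_2=t_1+\varrho^2/4$ and $d=\varrho-\max\{|x-z|,\sqrt{t_2-t}\}$. Let $d^2u$ attain its maximum over $\{d\ge0,\ t\le t_2\}$ at a point where $d=d_*$ and $u=L$. Then $u\le4L$ in the backward parabolic cylinder of radius $d_*/2$ at that point. If $d_*^2L\ge16\Lambda$, Lemma \ref{peak} applies and contradicts the bound $c_*/2$. So $d^2u\le16\Lambda$, which proves the claim in this case.

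In general, let $\lambda$ be small. For some $j\le8\pi/\lambda+1$, and with $\varrho=\lambda^jr$, the annulus $B_\varrho(z)\setminus B_{\lambda\varrho}(z)$ has $\mu_{t_1}$-mass at most $\lambda$. It is enough to prove that $\beta:=\mu_{t_1}(B_{\lambda\varrho}(z))\le c_*/4$. Suppose not, and put $s=\sqrt\lambda\varrho$. For $t_1-\sqrt\lambda s^2\le t\le t_1$, (\ref{ball}) gives
\[
\beta-C\sqrt\lambda\le\mu_t(B_s(z))\le\mu_t(B_{\varrho/2}(z))\le\beta+C\sqrt\lambda<8\pi .
\]
Take $\psi=s^2\Psi((x-z)/s)$, where $0\le\Psi\in C^\infty_c(B_2)$ and $\Psi=|x|^2$ on $B_1$. There are no atoms in the support of $\psi$, we have $a\ge1$, and $|q_{A\nabla\psi}|\le C\sqrt\lambda$ if one of the points is outside $B_{\varrho/2}(z)$. Therefore, for small $\lambda$,
\[
\frac d{dt}\int\psi\,d\mu_t\ge A(z)\Big(4\beta-\frac{\beta^2}{2\pi}\Big)-C\sqrt\lambda\ge c\delta .
\]
On the other hand $\int\psi\,d\mu_{t_1}\le C\lambda s^2$. Thus $\int\psi\,d\mu_t$ is negative at $t=t_1-\sqrt\lambda s^2$ if $\lambda$ is small in terms of $\delta$, a contradiction.
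\end{proof}

\section{The limit $\e\to0$: Vanishing of the defect measure.}

The Separation Lemma of \cite[Section 9]{LSV} determines the trace of the defect measure. A rescaling at Lebesgue points determines all of it.

\begin{proposition}\label{lim}
Every sequence $\e\to0$ has a subsequence along which $\mu^\e_t\rightharpoonup\mu_t$, locally uniformly in $t$. The family $\mu$ is admissible, and $\mu_t\ge c(t)\,dx$ with $c(t)>0$ for $t>0$. Moreover $u^\e\to u$ locally uniformly in $\{t>0\}\setminus S$ and, in every chart,
\begin{equation}\label{abar}
a\,\mu_t^\e\,dt\rightharpoonup\Big(gu\,dx+\sum_{x\in S_t}\frac{\alpha^2}{8\pi}\delta_x\Big)dt .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1.} Compactness follows from (\ref{lip}). Let $S$ be the set of points at which $\mu_t$ has, in a chart, an atom of mass at least $8\pi$. Near any other point $u^\e$ is uniformly bounded, by Proposition \ref{crit} or by (\ref{mp}). This gives (a), and the H\"older estimates give the local uniform convergence. For small $t>0$ the limit is a bounded solution of (\ref{ks1}), and it is positive by the strong maximum principle. The lower bound for later times follows from (\ref{mp}).

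\emph{Step 2.} Let $\chi_\delta$ be a continuous radial cutoff, equal to one on $B_\delta$ and supported in $B_{2\delta}$. With $e=(x-y)/|x-y|$, define the uniformly bounded functions
\begin{align*}
\Theta^{\e,\delta}(x,t)&=aI-\frac1{4\pi}\int\chi_\delta(x-y)\,e\otimes e\,d\mu_t^\e(y),\\
b^{\e,\delta}(x,t)&=-\frac1{4\pi}\int\chi_\delta(x-y)\frac{A(x)-A(y)}{|x-y|}\,e\,d\mu_t^\e(y).
\end{align*}
We expand $q_{A\nabla\psi}$ for $|x-y|\le2\delta$. Up to an error that vanishes with $\delta$ uniformly in $\e$, the derivative of $\int\psi\,d\mu^\e_t$ equals
\[
\int\big(A\Theta^{\e,\delta}:\nabla^2\psi+b^{\e,\delta}\cdot\nabla\psi+A\nabla\psi\cdot\nabla h^\e\big)d\mu^\e_t+\iint(1-\chi_\delta)\,q_{A\nabla\psi}\,d\mu_t^\e\,d\mu^\e_t .
\]
Let $\e\to0$ and then $\delta\to0$ along subsequences. The products of $\mu_t^\e dt$ with $a$, $\Theta^{\e,\delta}$, $b^{\e,\delta}$ converge to the products of $\mu_tdt$ with bounded functions $\bar a$, $\Theta$, $b$. Outside $S$ these equal $1$, $I$, $0$. On $S$ we have $\operatorname{tr}\Theta=2\bar a-\alpha/4\pi$. We obtain (\ref{lw}) with the additional term
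\begin{equation}\label{defect}
\sum_{x\in S_t}\alpha A\,\Theta:\nabla^2\psi .
\end{equation}
Both admissibility and (\ref{abar}) will follow if $\Theta=0$ on $S_t$ for almost every $t$.

\emph{Step 3.} Let $U$ range over the closed balls with rational centre and radius. Let $t_0$ be a Lebesgue point of all the functions
\[
t\mapsto\max_{x\in U}\mu_t(\{x\}),\qquad t\mapsto\int_{U\cap S_t}\Theta\,d\mu_t .
\]
Let $x_0$ be an atom of $\mu_{t_0}$, of mass $\alpha$. Choose $U$ with $x_0$ in its interior and $\mu_{t_0}(U)<\alpha+1$. Then $\mu_t(U)<\alpha+2$ for $t$ near $t_0$.

Put $\nu^r_\sigma(E)=\mu_{t_0+r^2\sigma}(x_0+rE)$ for $0\le\sigma\le1$. Along a subsequence $r\to0$ these converge to measures $\nu_\sigma$ of mass $\alpha$, with $\nu_0=\alpha\delta_0$. For $\sigma$ outside a set whose measure tends to zero, $U$ contains exactly one atom, of mass $\alpha+o(1)$. By (\ref{ball}) it lies within distance $Cr$ of $x_0$. Hence $\nu_\sigma=\alpha\delta_{z(\sigma)}$, with $z$ continuous and $z(0)=0$. The remaining mass of $\nu^r_\sigma$ in bounded sets tends to zero in measure in $\sigma$. So in the rescaled equation every term on the right tends to zero except (\ref{defect}), and
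\[
\psi(z(\sigma))-\psi(0)=A(x_0)\int_0^\sigma\Theta(x_0,t_0):\nabla^2\psi(z(s))\,ds\quad\text{for }\psi\in C^2_c(\R^2).
\]
Functions $\psi$ that are linear near the range of $z$ give $z\equiv0$. Quadratic ones then give $\Theta(x_0,t_0)=0$.
\end{proof}

\section{Persistence of the Dirac masses.}

Let $\mu$ be admissible, let $t_0>0$, and let $x_0\in B_{1/2}$ be an atom of $\mu_{t_0}$ of mass $\alpha_0$. Given $\eta>0$, weak continuity provides $R,\tau>0$ such that
\begin{equation}\label{Rtau}
\mu_t(\bar B_R(x_0))\le\alpha_0+\eta,\qquad\mu_t(B_{R/4}(x_0))\ge\alpha_0-\eta\qquad(t_0\le t\le t_0+\tau).
\end{equation}
In a boundary chart we always choose such balls either centred on the axis or disjoint from it.

\begin{proposition}\label{pers}
Assume that $\mu_{t_0}\ge c_0\,dx$ for some $c_0>0$, and that $\eta$ is small in terms of $M$ and $\Omega$. Then for $t_0\le t\le t_0+\tau$ the ball $B_R(x_0)$ contains exactly one atom $\xi(t)$. It depends continuously on $t$, and it stays on the axis if $x_0$ is there. Its mass $\alpha(t)$ is nondecreasing, and $\alpha(t)>8\pi$ for $t>t_0$.
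\end{proposition}

\subsection{A monotonicity estimate.}

We use the weight $k(x)=(1-|x|^2)_+^2$, which appears in the blow-up criteria of \cite{BCKZ}, and we optimize over its centre:
\[
W_r(t)=\max_{|z-x_0|\le R/2}\int k\Big(\frac{x-z}r\Big)d\mu_t(x).
\]
This is a Lipschitz function of $t$. As $r\to0$ it tends to the mass of the largest atom in $B_R(x_0)$, or to zero if there is none. Let $z=z(t)$ be a measurable choice of maximizer, and let $\nu$ be the image of $\mu_t$ under $x\mapsto(x-z)/r$. Let $\nu^c$ be its nonatomic part, and put
\[
\beta=\nu(B_1),\qquad\beta^c=\nu^c(B_1),\qquad V_i=\int_{B_1}|x|^i\,d\nu\quad(i=1,2).
\]

\begin{lemma}\label{key}
If $r$ is small, then for almost every $t\in[t_0,t_0+\tau]$ such that $W_r(t)\ge\max\{8\pi,\alpha_0-\eta\}$ we have
\begin{align}
r^2W_r'&\ge c\,(W_r-8\pi+V_2)-CrV_1&&\text{if $B_R(x_0)$ contains no atom},\label{k1}\\
r^2W_r'&\ge c\,(\beta^c+V_1)&&\text{otherwise}.\label{k2}
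\end{align}
\end{lemma}

\begin{proof}
For $\psi=k((\cdot-z)/r)$, the right-hand side of (\ref{lw}) is a bounded measurable function of $t$ with values in the continuous functions of $z$. At its Lebesgue points (\ref{lw}) holds for all $z$ at once. If $W_r$ is also differentiable there, $W'_r$ equals this right-hand side at any maximizer.

By (\ref{Rtau}) the maximizer is interior, so that
\begin{equation}\label{cen}
\int_{B_1}(1-|x|^2)\,x\,d\nu=0 .
\end{equation}
Again by (\ref{Rtau}), for small $r$,
\begin{equation}\label{small}
V_2\le\beta-W_r\le\min\{2\eta,2V_2\},\qquad\int_{|x|\ge1}|x|^{-2}d\nu\le3\eta .
\end{equation}
Moreover every atom in $B_R(x_0)$ has a rescaled position with $|x|^2\le\eta$.

The field $X=(A(z+rx)-A(z))\nabla k$ satisfies
\[
|X(x)-X(y)|\le Cr\big(|x|1_{B_1}(x)+|y|1_{B_1}(y)\big)|x-y| ,
\]
and $|\nabla k|\le4|x|1_{B_1}$. Hence the variation of $A$ and the terms with $h$ and $b$ contribute $O(rV_1)$, and
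\[
r^2W_r'\ge A(z)Q_0-CrV_1,\qquad Q_0:=\int\Delta k\,d\nu^c+\iint_{x\ne y}q_{\nabla k}\,d\nu\,d\nu .
\]
In $B_1$ we have $\Delta k=16|x|^2-8$. For $x,y\in B_1$,
\[
\pi q_{\nabla k}=1-\frac{|x|^2+|y|^2}2-\frac{(|x|^2-|y|^2)^2}{2|x-y|^2}\ge1-|x|^2-|y|^2-x\cdot y .
\]
For $|y|<1\le|x|$,
\[
\pi q_{\nabla k}=-(1-|y|^2)\,y\cdot\frac{x-y}{|x-y|^2}\ge-(1-|y|^2)\,y\cdot\frac x{|x|^2}-\frac{2|y|^2}{|x|^2},
\]
because $\big|\frac{x-y}{|x-y|^2}-\frac x{|x|^2}\big|=\frac{|y|}{|x||x-y|}$ and $|x-y|\ge|x|(1-|y|)$. The first term on the right integrates to zero by (\ref{cen}). Therefore
\begin{equation}\label{Q0}
\begin{split}
Q_0\ge{}&\int_{B_1}(16|x|^2-8)\,d\nu^c-C\eta V_2\\
&+\frac1\pi\iint_{x,y\in B_1,\ x\ne y}(1-|x|^2-|y|^2-x\cdot y)\,d\nu\,d\nu .
\end{split}
\end{equation}

Suppose that there is no atom. Then (\ref{Q0}) reads
\[
Q_0\ge\frac1\pi(\beta-8\pi)(\beta-2V_2)-\frac1\pi\Big|\int_{B_1}x\,d\nu\Big|^2-C\eta V_2 .
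\]
By (\ref{cen}), $|\int_{B_1}x\,d\nu|\le V_2$. By (\ref{small}), $\beta-8\pi\ge W_r-8\pi+V_2$. This gives (\ref{k1}).

Suppose that there are atoms. Since their masses are at least $8\pi$, the pairs formed by an atom and a point of $\nu^c$ contribute at least $\int_{B_1}(16(1-|x|^2)-C\sqrt\eta)\,d\nu^c$ to (\ref{Q0}). The pairs of points of $\nu^c$ contribute at least $-C\eta\beta^c$. Any two distinct atoms contribute more than $1$. Thus $Q_0\ge7\beta^c-C\eta V_2$, and we may add $1$ on the right if there are several atoms. In that case $V_2\le V_1\le C\sqrt\eta$. If there is a single atom, (\ref{cen}) gives $V_2\le V_1\le3\beta^c$. In both cases (\ref{k2}) follows for small $r$.
\end{proof}

\subsection{Masses of critical size.}

The error $rV_1$ in (\ref{k1}) reflects the curvature of $\partial\Omega$. When $\alpha_0=8\pi$ it can be of the same order as the gain that comes from $\mu_{t_0}\ge c_0\,dx$. To absorb it we use the following theorem of Blanchet, Carrillo and Masmoudi \cite{BCM}.

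\medskip
\noindent\emph{Let $n\geq0$ solve $\partial_tn=\Delta n-\nabla\cdot(n\nabla N*n)$ in $\R^2\times(0,\infty)$, with mass $8\pi$ and finite second moment, and let $n$ be bounded on bounded time intervals. Then $n(\cdot,t)$ converges weakly, as $t\to\infty$, to a Dirac mass $8\pi$ at the centre of mass.}

\medskip
\noindent The theorem is stated in \cite{BCM} for a free energy solution with the given data. The function $n$ is such a solution, and there is only one \cite{EM}.

\begin{lemma}\label{critical}
Under the assumptions of Proposition \ref{pers}, $B_R(x_0)$ contains an atom of mass larger than $8\pi$ at some time in $[t_0,t_0+\tau]$.
\end{lemma}

\begin{proof}
Constants may now depend on $c_0$. Suppose that all the atoms in question have mass $8\pi$. When one is present, $\beta^c=\beta-8\pi\ge W_r-8\pi$. So (\ref{k2}) implies (\ref{k1}), which therefore holds at almost every time with $W_r\ge8\pi$.

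We have $W_r(t_0)\ge8\pi+2c_1r^2$ for some $c_1>0$. We claim that, for all small $r$,
\begin{equation}\label{claim}
W_r\ge8\pi+c_1r^2\quad\text{in }[t_0,t_0+\tau].
\end{equation}
Granted this, we let $r\to0$ and find an atom at every time. Then (\ref{k2}) gives $r^2W_r'\ge c(W_r-8\pi)$. Hence $W_r(t_0+\tau)\ge c_1r^2e^{c\tau/r^2}$, which is absurd for small $r$.

Suppose that (\ref{claim}) fails along a sequence $r\to0$. Then there are intervals $[s,s']$ in which $W_r-8\pi$ passes from $2c_1r^2$ to $c_1r^2$ and stays between these values. Since $V_1\le C\sqrt{V_2}$, (\ref{k1}) gives $W_r'\ge-C$ there, and so $s'-s\ge cr^2$. Since $W_r(t)\le W_r(s)$, it also gives
\[
\int_s^t(r^2+V_2)\le Cr\int_s^tV_1\qquad(s\le t\le s').
\]
We now take $r^2$ as the unit of length and write $t=s+r^4\sigma$. In this unit the moments of $\mu_t|_{B_r(z(t))}$ about $z(t)$ are $\hat V_1=V_1/r$ and $\hat V_2=V_2/r^2$. For every fixed $T$ and small $r$,
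\begin{equation}\label{avg}
\int_0^T(1+\hat V_2)\,d\sigma\le C\int_0^T\hat V_1\,d\sigma,\qquad\text{whence}\qquad\int_0^T\hat V_2\,d\sigma\le CT .
\end{equation}
By (\ref{small}), the mass of $B_r(z(t))$ lies between $8\pi$ and $8\pi+Cr^2(1+\hat V_2)$.

Choose $\sigma\in[0,1]$ with $\hat V_2\le C$, and rescale $\mu$ about the corresponding point $z(t)$. A subsequence of the rescaled measures $\nu^r_\sigma$ converges to a family $(\nu_\sigma)_{\sigma\ge0}$ of mass $8\pi$, with finite second moment at one time. We test the rescaled form of (\ref{lw}) with $x_i$ and $|x|^2$, cut off at radius $L$. The function $4\beta-\beta^2/2\pi$ vanishes at $8\pi$, which is both the total mass of $\nu_\sigma$ and the mass of any atom of $\mu_t$ in $B_R(x_0)$. So in the limit $r\to0$ the derivatives are $O(1/L)$ and $O(\nu_\sigma(\R^2\setminus B_L))$ respectively. Letting $L\to\infty$, we see that the centre of mass and the variance of $\nu_\sigma$ are constant.

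If the variance is zero, $\nu_\sigma$ is a fixed Dirac mass. Otherwise no $\nu_\sigma$ has an atom of mass $8\pi$. By compactness, on a bounded time interval all the balls of some fixed radius then have mass at most $8\pi-\delta'$, with $\delta'>0$. Proposition \ref{crit} shows that $\nu_\sigma$ has a density that is bounded on bounded time intervals. Up to a constant factor in time it solves the equation in the plane, so the theorem of \cite{BCM} applies.

In both cases, given a small $\delta>0$ there are $T_\delta$ and a disc $D$ of radius $\delta$ such that, for every $T>T_\delta$ and all small $r$,
\[
\nu^r_\sigma(D)\ge8\pi-2\delta^2\qquad(T_\delta\le\sigma\le T).
\]
At these times
\begin{equation}\label{gain}
\hat V_1\le C\delta(1+\hat V_2).
\end{equation}
Indeed, if $\hat V_2\ge\delta^{-2}$ this follows from $\hat V_1\le C\hat V_2^{1/2}$. If not, the disc of radius $1/\delta$ about the rescaled point $z(t)$ has mass at least $8\pi-1$, so it meets $D$ by (\ref{Rtau}). Thus $D$ lies in the rescaled ball $B_r(z(t))$. The rest of this ball has mass at most $3\delta^2$, and it contributes at most $C\delta\hat V_2^{1/2}$ to $\hat V_1$. By (\ref{cen}), $D$ is within distance $C\delta(1+\hat V_2^{1/2})$ of the centre. This proves (\ref{gain}).

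From (\ref{avg}) and (\ref{gain}) we get
\[
\int_0^T(1+\hat V_2)\le CT_\delta+C\delta\int_0^T(1+\hat V_2).
\]
This is impossible if $\delta$ is small and $T$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pers}]
Suppose that at a time $s\in[t_0,t_0+\tau]$ there is an atom in $B_R(x_0)$ of mass $\alpha'\ge\alpha_0$, with $\alpha'>8\pi$. Since $cV_2-CrV_1\ge-Cr^2$, Lemma \ref{key} shows that, for small $r$, $W_r'\ge0$ almost everywhere on the set where
\[
W_r\ge\max\{\alpha_0-\eta,\ (\alpha'+8\pi)/2\}.
\]
Hence $W_r\ge\alpha'$ in $[s,t_0+\tau]$. Letting $r\to0$ we obtain an atom of mass at least $\alpha'$ at each of these times.

If $\alpha_0>8\pi$ we take $s=t_0$. If $\alpha_0=8\pi$, Lemma \ref{critical} with smaller values of $\tau$ provides times $s$ arbitrarily close to $t_0$. By (\ref{Rtau}) there is no room for a second atom. By symmetry, the only one is on the axis if $x_0$ is. It moves continuously because $S$ is closed. The first paragraph, applied at every $s>t_0$, gives the monotonicity.
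\end{proof}

\section{The self-interaction of a Dirac mass.}

The function $b$ in Proposition \ref{lim} corresponds to the curvature terms in the weak formulation of \cite[Section 8]{LSV}. It depends on the inner structure of the aggregates, and we determine it by means of the entropy dissipation.

\begin{proposition}\label{ex}
Every limit $\mu$ given by Proposition \ref{lim} is a measure valued solution.
\end{proposition}

By Propositions \ref{crit} and \ref{pers}, each $t_0>0$ is followed by an interval in which all the atoms are as in Proposition \ref{pers}. Countably many such open intervals cover all but countably many times. So it suffices to prove (\ref{b}) for one atom $\xi(t)\in B:=B_{R/2}(x_0)$, of mass $\alpha(t)>8\pi$, in a compact interval $I\subset(t_0,t_0+\tau)$.

We have
\[
\frac d{dt}\int_\Omega\Big(u^\e\log u^\e+\frac{\e(u^\e)^m}{m-1}-\frac{u^\e v^\e}2\Big)=-\mathcal D^\e,\qquad\mathcal D^\e:=\int_\Omega\frac{|J|^2}{u^\e}.
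\]
By Proposition \ref{press}, $v^\e\le C\log(2+\|u^\e\|_\infty)\le C|\log\e|$. Hence $\int_I\mathcal D^\e\,dt=O(|\log\e|)$. Put $r=1/|\log\e|$. Along a subsequence, $r^2\mathcal D^\e(t)\to0$ for almost every $t\in I$. At these times, by Cauchy-Schwarz and the conformal invariance of $\mathcal D^\e$,
\begin{equation}\label{bal}
\int J\cdot Y^\e\,dx\to0\quad\text{whenever }\|Y^\e\|_\infty=O(r).
\end{equation}
Define
\[
P^\e(t)=\int_B(a-1)\,d\mu_t^\e,\qquad M^\e(t)=\max_{z\in\bar B}\mu_t^\e(B_r(z)).
\]
By (\ref{abar}), $P^\e\rightharpoonup\alpha(\alpha/8\pi-1)$ weakly-$*$ in $L^\infty(I)$.

\begin{lemma}\label{one}
Along a subsequence, $M^\e(t)\to\alpha(t)$ for almost every $t\in I$.
\end{lemma}

\begin{proof}
Clearly $\limsup M^\e(t)\le\alpha(t)$. We show that, at every time for which (\ref{bal}) holds,
\begin{equation}\label{PM}
\limsup_{\e\to0}\Big[P^\e-\alpha\Big(\frac{M^\e}{8\pi}-1\Big)_+\Big]\le0 .
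\end{equation}
We may pass to subsequences freely for this purpose.

Let $\Sigma=\{x\in\bar B:\mu_t^\e(B_{r^2}(x))\ge\pi\}$. In $B\setminus\Sigma$, Proposition \ref{crit} gives $u^\e\le Cr^{-4}$, so $a\to1$ uniformly there. The set $\Sigma$ is covered by a bounded number of balls of radius $2r^2$, whose centres tend to $\xi(t)$. We merge those at mutual distance $O(r^2)$. This yields centres $z_i$, and a factor $L\to\infty$ that grows slowly enough, with the following properties:
\begin{itemize}
\item $L^2r^2\le r$, and the balls $B_{L^2r^2}(z_i)$ are disjoint;
\item the balls $B_{Lr^2}(z_i)$ cover $\Sigma$;
\item the masses of $B_{Lr^2}(z_i)$ and $B_{L^2r^2}(z_i)$ have the same limit $\beta_i$.
\end{itemize}
Then $\sum\beta_i\le\alpha$ and $\beta_i\le\liminf M^\e$.

In (\ref{flux}) take for $Y$ the field $x-z_i$, cut off between the radii $Lr^2$ and $2Lr^2$. The mass in the annulus between $Lr^2$ and $L^2r^2$ tends to zero, $a$ is bounded, and the mass farther away contributes $O(1/L)$. By (\ref{bal}),
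\[
2\int_{B_{Lr^2}(z_i)}a\,d\mu_t^\e\to\frac{\beta_i^2}{4\pi}.
\]
Thus $P^\e\to\sum\beta_i(\beta_i/8\pi-1)$, and (\ref{PM}) follows.

We integrate (\ref{PM}) over $I$ and use Fatou's lemma and the weak limit of $P^\e$:
\[
\liminf\int_I\alpha\Big(\frac{M^\e}{8\pi}-1\Big)_+dt\ge\int_I\alpha\Big(\frac{\alpha}{8\pi}-1\Big)dt .
\]
Since $\limsup M^\e\le\alpha$ and $\alpha>8\pi$, this forces $M^\e\to\alpha$ in measure.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ex}]
Let $\psi\in C^2_c(B)$, which we may take even if $\xi$ is on the axis. Fix $t$ as in (\ref{bal}) and Lemma \ref{one}, and let $z$ realize $M^\e(t)$. Then $z\to\xi(t)$, and the restriction of $\mu^\e_t$ to $B\setminus B_r(z)$ converges to $gu$ in $L^1(B)$.

Let $\chi_r$ be a standard cutoff, equal to one on $B_r(z)$ and supported in $B_{2r}(z)$. Put
\[
Y=(1-\chi_r)\nabla\psi+\chi_r\,g\,A(z)\nabla\psi(z).
\]
The Lipschitz field $\nabla\psi-gA(z)\nabla\psi(z)$ vanishes at $z$. Hence $Y$ is Lipschitz uniformly in $\e$, and $Y-\nabla\psi=O(r)$. By (\ref{bal}), $\int J\cdot\nabla\psi=\int J\cdot Y+o(1)$.

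The field $AY$ is constant in $B_r(z)$. So the pairs of points of that ball do not contribute to $\Q_{\mu^\e_t}(AY)$, and $\Q_{\mu_t^\e}(AY)\to\Q_{\mu_t}(A\nabla\psi)$. In $B_r(z)$ we have $A\nabla\cdot Y=-\nabla\psi(\xi)\cdot\nabla A(\xi)+o(1)$. On the axis this uses $\partial_2\psi(\xi)=0$. Therefore (\ref{flux}) gives
\[
\frac d{dt}\int\psi\,d\mu_t^\e=\int u\Delta\psi\,dx+\Q_{\mu_t}(A\nabla\psi)-(\alpha+P^\e)\nabla\psi(\xi)\cdot\nabla A(\xi)+o(1).
\]
All the terms are bounded, and $\alpha+P^\e\rightharpoonup\alpha^2/8\pi$. Integrating in time we obtain (\ref{lw}) with (\ref{b}). Lemma \ref{loc} concludes the proof.
\end{proof}

\section{Regularity near a Dirac mass. Point dynamics.}

Near an atom of mass $\alpha$, the operator $\LL$ acts on radial functions like the heat operator in dimension $2+\alpha/2\pi\ge6$. In this dimension a singularity $o(|x|^{-2})$ is removable. We write
\[
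\Gamma(d,t)=d^{-1/4}(d^2+t)^{-7/8}.
\]

\begin{proposition}\label{near}
For every small $\theta>0$ there is $\eta>0$ with the following property. Let $\mu$ be a measure valued solution and $t_0>0$. Assume that for $t_0\le t\le t_0+\tau$ the ball $B_R(x_0)$ contains exactly one atom $\xi(t)$, that $\xi(t)\in B_{R/4}(x_0)$, and that $\int_{B_R(x_0)}gu\le\eta$. Then there is $R_1>0$, depending only on $\theta$, $R$ and a lower bound for $t_0$, such that for $0<d:=|x-\xi(t)|\le R_1$ and $s,t\in[t_0,t_0+\min\{\tau,R_1^2\}]$,
\begin{gather}
|\xi(t)-\xi(s)|\le\theta|t-s|^{1/2},\qquad\Big|\nabla v+\frac\alpha{2\pi}\frac{x-\xi}{d^2}\Big|\le\frac{C\theta}d,\label{n1}\\
u+d|\nabla u|+d^2|\nabla^2u|+d^2|\partial_tu|\le C\theta\,\Gamma(d,t-t_0).\label{n2}
\end{gather}
In the interior of this time interval, $u$ is continuous across the curve $\xi$, the functions $\alpha,\xi$ are $C^1$, and (\ref{odea}), (\ref{odex}) hold.
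\end{proposition}

\begin{proof}
We measure time from $t_0$.

\emph{Step 1: Scale invariant bounds.} The curve $\xi$ is continuous because $S$ is closed. For $s<t$ put $r=\sqrt{t-s}$. Use in (\ref{lw}) the function $\psi_i=x_i-\xi_i(s)$, cut off between the distances $r$ and $2r$ from $\xi(s)$. While the atom stays in $B_r(\xi(s))$, the right-hand side is $O(\eta/r+1/R)$, and
\[
\int\psi_i\,d\mu=\alpha\,(\xi_i-\xi_i(s))+O(\eta r).
\]
Thus $|\xi-\xi(s)|\le C(\eta+r/R)r$ up to time $t$. This gives the first estimate in (\ref{n1}).

The ball $B_{d/2}(x)$ has mass at most $\eta$. By Proposition \ref{crit}, $u\le Cd^{-2}$ in a two-sided cylinder of size $cd$ about $(x,t)$. By (\ref{vh}), (\ref{lip}) and the interior estimates, $u$ and $\nabla v$ obey scale invariant H\"older bounds there, and so does $\nabla^2u$. We interpolate between these bounds and the mass bound $\eta$ at time $t$, and use (\ref{nd}) for $\partial_tu$. For small $\eta$ we get
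\begin{equation}\label{rough}
u+d|\nabla u|+d^2|\nabla^2u|+d^2|\partial_tu|\le\theta d^{-2}.
\end{equation}
The second estimate in (\ref{n1}) follows from (\ref{vh}): use (\ref{rough}) in $B_{d/2}(x)$ and the mass bounds outside. We take $R_1$ so small that all this holds for $d\le4R_1$.

\emph{Step 2: A barrier.} We use the regularized distance of Lieberman \cite{Li}. Extend $\xi$ by constants, and let $\xi_\rho$ be its mollification in time at scale $\rho^2$. Define $\rho(x,t)$ by $\rho=|x-\xi_\rho(t)|$. By (\ref{n1}),
\[
|\xi_\rho-\xi|\le C\theta\rho,\qquad|\partial_\rho\xi_\rho|\le C\theta,\qquad|\partial_\rho^2\xi_\rho|+|\partial_t\xi_\rho|\le C\theta/\rho .
\]
Hence $\rho$ is well defined and smooth off the curve, and
\[
\frac\rho d=1+O(\theta),\quad\nabla\rho=\frac{x-\xi}d+O(\theta),\quad\rho\Delta\rho=1+O(\theta),\quad\rho\,\partial_t\rho=O(\theta).
\]
Put $\kappa=\alpha/2\pi\ge4$. For $\phi=\phi(\rho,t)$,
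\begin{equation}\label{Lphi}
\LL\phi=g\phi_t-\phi_{\rho\rho}-\frac{1+\kappa}\rho\phi_\rho+O(\theta)\Big(|\phi_{\rho\rho}|+\frac{|\phi_\rho|}\rho\Big).
\end{equation}
If $\phi>0$ and $\sigma=-\rho\phi_\rho/\phi$, the second and third terms add up to
\[
\big(\sigma(\kappa-\sigma)+\rho\sigma_\rho\big)\phi/\rho^2 .
\]
For $\phi=\rho^{-3}$ we have $\sigma=3$. For $\phi=\Gamma(\rho,t/4)$ we have $\frac14\le\sigma\le2$, $\sigma_\rho\ge0$ and $g\phi_t\ge-\phi/(4\rho^2)$. So both functions satisfy $\LL\phi\ge\phi/(2\rho^2)$, whereas $\LL u\le C\theta u/\rho^2$.

By (\ref{rough}), $u\le C\theta\,\Gamma(\rho,t/4)+\delta\rho^{-3}$ holds at $t=0$, on $\{\rho=3R_1\}$, and near the curve, for any $\delta>0$. By the maximum principle it holds throughout. We let $\delta\to0$ and obtain the bound for $u$ in (\ref{n2}). The bounds for the derivatives follow from (\ref{rough}) if $d^2\ge t$. If $d^2\le t$, they follow from the Schauder estimates for (\ref{nd}), regarded as a linear equation.

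\emph{Step 3: The motion.} For $t\ge t_1>0$ we have $u\le C_1d^{-1/4}$. In the rest of the proof constants may depend on $t_1$. The mass $\alpha$ is continuous, by weak continuity and this bound. So is the velocity
\[
U(t)=A(\xi)\,\nabla\big(v-\alpha N(\cdot-\xi)\big)(\xi)+b .
\]
The test function of Step 1 now gives
\[
\alpha(t)(\xi(t)-\xi(s))=\int_s^t\alpha U+O(|t-s|^{11/8}).
\]
Thus $\dot\xi=U$. By the computation in Lemma \ref{loc}, this is (\ref{odex}).

\emph{Step 4: Continuity of $u$.} For $t\ge t_1$ we have $\LL u\le C\rho^{-1/2}$. By (\ref{Lphi}), $\LL\rho^{3/2}\le-\rho^{-1/2}$, and $(\rho^2+t-t_1)^{-1/8}$ is a supersolution. Comparison with
\[
C(\rho^2+t-t_1)^{-1/8}+C(1-\rho^{3/2})+\delta\rho^{-3}
\]
shows that $u$ is bounded for $t\ge2t_1$. In particular $|\LL u|\le C$ there.

Let $\omega$ be the oscillation of $u$ in $Q_r=\{0<\rho<r,\ t_2-r^2<t\le t_2\}$. Fix a point with $\rho=r/2$ and $t=t_2-3r^2/4$. One of the functions $\sup_{Q_r}u-u$ and $u-\inf_{Q_r}u$ is at least $\omega/2$ at that point. Call it $w$. We apply Harnack's inequality in $\{r/4<\rho<3r/4\}$. For large $C$ it shows that the nonnegative supersolution $w+C(t-t_2+r^2)$ is at least $c\omega$ on $\{\rho=r/2,\ t\ge t_2-r^2/2\}$. Inside this cylinder we compare it with the subsolution
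\[
c\omega r^{-2}\big(\rho^2+t-t_2+r^2/4\big)-\delta\rho^{-3}.
\]
Letting $\delta\to0$, we get $w\ge c'\omega-Cr^2$ in $Q_{r/4}$. Hence $\operatorname{osc}_{Q_{r/4}}u\le(1-c')\operatorname{osc}_{Q_r}u+Cr^2$, and $u$ extends continuously to the curve.

\emph{Step 5: The mass.} Use in (\ref{lw}) the function $\psi=\chi((x-\xi(t))/r)$, where $\chi$ is a cutoff equal to one near the origin. Then
\[
\frac d{dt}\int\psi\,d\mu_t=\int u\,\big(\Delta\psi+\nabla v\cdot\nabla\psi-g\,\dot\xi\cdot\nabla\psi\big)\,dx .
\]
Now $u$ is continuous, $\nabla v-\alpha\nabla N(\cdot-\xi)$ is bounded, $\int\Delta\psi=0$ and $\int\nabla N(\cdot-\xi)\cdot\nabla\psi=1$. So the right-hand side tends to $\alpha\,u(\xi,t)$ as $r\to0$. This is (\ref{odea}).
\end{proof}

\section{Uniqueness.}

As in \cite{BM}, we exploit that the part of the solution surrounding an atom is small in a scale invariant sense. Here we compare two solutions in frames attached to their own atoms. We use an $L^1$ norm whose weight vanishes at the atom, so that the attraction of the atom becomes a dissipative term.

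\begin{proposition}\label{uniq}
Let $\mu^1,\mu^2$ be measure valued solutions with $\mu^1_{t_0}=\mu^2_{t_0}\ge c_0\,dx$ for some $t_0,c_0>0$. Then they coincide in an interval $[t_0,t_0+\tau]$ with $\tau>0$.
\end{proposition}

\begin{proof}
We measure time from $t_0$. Superscripts label the two solutions. Let $x_j$ be the atoms at time $0$, each one considered in a chart. Fix a small $\theta$, to be chosen in terms of $M$ and $\Omega$. By Propositions \ref{crit}, \ref{pers} and \ref{near}, there are $\varrho,\tau>0$ with the following properties for $t\le\tau$:
\begin{itemize}
\item The atoms of $\mu^i_t$ are points $\xi^i_j(t)\in B_{\varrho/100}(x_j)$, with masses $\alpha_j^i(t)$.
\item The balls $B_{5\varrho}(x_j)$ have disjoint images, and (\ref{n1}), (\ref{n2}) hold for $d\le5\varrho$.
\item Outside the balls $B_{\varrho/20}(x_j)$, the functions $u^i$, $\nabla u^i$, $\partial_tu^i$, $\nabla v^i$ are bounded.
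\end{itemize}
We write $C_\varrho$ for constants that may depend on $\varrho$, $\theta$ and the solutions, but not on $t$. We reduce $\tau$ whenever convenient.

\emph{Step 1: The functional.} Let $\chi$ be a radial cutoff, equal to one on $B_{\varrho/2}$ and supported in $B_\varrho$. Put
\[
\omega=|x|^{1/2}\chi,\qquad\chi_j=\chi(\cdot-x_j),\qquad\omega_0=1-\sum_j\chi(4(\cdot-x_j)).
\]
We regard $\omega_0$ as a function on $\bar\Omega$, where it satisfies the Neumann condition. In the $j$-th chart a hat denotes translation to the atom of the solution concerned. Thus $\hat u^i(x,t)=u^i(x+\xi^i_j(t),t)$ and $\hat g^i=g(x+\xi^i_j(t))$. Define $w_j=\hat u^1-\hat u^2$, $w_0=u^1-u^2$ and
\begin{gather*}
e_j=|\xi^1_j-\xi^2_j|+\Big|\int\chi_j\,d(\mu^1_t-\mu^2_t)\Big|,\\
E=\int_\Omega|w_0|\omega_0+\sum_j\Big(\int\hat g^1|w_j|\omega+e_j\Big),\\
D=\sum_j\int|w_j|\,|x|^{-3/2}\chi,\qquad\Xi=D+E/t .
\end{gather*}
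The two solutions agree at time $0$. By (\ref{n1}) and (\ref{n2}), $|w_j|\le C\sqrt t\,|x|^{-3}$ for $\sqrt t\le|x|\le\varrho$. We use (\ref{n2}) directly for $|x|\le\sqrt t$. The other terms of $E$ are $O(\sqrt t)$. Hence
\begin{equation}\label{apr}
E(t)\le C_\varrho t^{1/4}.
\end{equation}

\emph{Step 2: Differences of the coefficients.} For $\varrho/10\le|x|\le4\varrho$ we have $|w_j(x)-w_0(x+\xi^1_j)|\le C_\varrho e_j$. So the $L^1$ norms of $w_0$ outside the balls $B_{\varrho/8}(x_j)$, and of $w_j$ in $B_{4\varrho}\setminus B_{\varrho/2}$, are at most $C_\varrho E$. Also
\[
|x|^{-l}\le t^{3/4-l/2}\big(|x|^{-3/2}+|x|^{1/2}/t\big)\qquad(l=0,1).
\]
For small $t$ this yields
\begin{equation}\label{d1}
\int_{B_{4\varrho}}|w_j|\,|x|^{-l}\le Ct^{3/4-l/2}\,\Xi,\qquad|\alpha^1_j-\alpha_j^2|\le Ct^{3/4}\,\Xi .
\end{equation}
The second bound holds because $\alpha^i_j=\int\chi_j\,d\mu^i_t-\int\chi_jgu^i$. It follows that
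\begin{equation}\label{d2}
\Big|\int\phi\,d(\mu^1_t-\mu^2_t)\Big|\le C_\varrho\|\phi\|_{W^{1,\infty}}\,t^{3/4}\,\Xi .
\end{equation}
Split $v^i$ by means of a cutoff $\zeta_j$, equal to one on $B_{2\varrho}(x_j)$ and supported in $B_{3\varrho}(x_j)$. By (\ref{vh}) and (\ref{d2}), for $|x|\le\varrho$,
\begin{equation}\label{d3}
\nabla(\hat v^1-\hat v^2)=(\alpha^1_j-\alpha^2_j)\nabla N+\nabla N*\varpi+O(C_\varrho t^{3/4}\Xi).
\end{equation}
Here $\varpi$ is the difference of the translates of $\zeta_jgu^1$ and $\zeta_jgu^2$. Thus $|\varpi|\le(|w_j|+C_\varrho e_j\hat u^2)1_{B_{4\varrho}}$, and $\|\varpi\|_{L^1}\le Ct^{3/4}\Xi$.

By scaling and rearrangement,
\begin{equation}\label{ints}
\begin{gathered}
\int\frac{\Gamma(|x|,t)}{|x|}\,dx=Ct^{-1/2},\qquad\int\frac{\Gamma(|x|,t)}{|x|^{1/2}}\,dx=Ct^{-1/4},\\
\sup_y\int\frac{\Gamma(|x|,t)}{|x|^{1/2}|x-y|}\,dx=Ct^{-3/4}.
\end{gathered}
\end{equation}
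We now use the formula $\dot\xi=U$ from the proof of Proposition \ref{near}. In it $b$ is a Lipschitz function of $(\alpha,\xi)$ along the axis, and also in each half disc. By (\ref{d1}) and (\ref{ints}), for small $t$,
\begin{equation}\label{d4}
|\dot\xi^i_j|\le C\theta t^{-1/2},\qquad|\dot\xi^1_j-\dot\xi_j^2|\le Ct^{1/4}\,\Xi .
\end{equation}

\emph{Step 3: The outer terms.} We have $\|\nabla(v^1-v^2)\|_{L^1(\operatorname{supp}\omega_0)}\le C_\varrho t^{3/4}\Xi$. To see this, apply (\ref{d2}) to the sources close to the atoms, and (\ref{d1}) and the integrability of $\nabla G$ to the others. Kato's inequality for $w_0$, formula (\ref{lw}) for $\chi_j$, and (\ref{d4}) then give
\begin{equation}\label{outer}
\frac d{dt}\Big(\int_\Omega|w_0|\omega_0+\sum_je_j\Big)\le C_\varrho t^{1/4}\,\Xi .
\end{equation}

\emph{Step 4: The inner terms.} We omit the index $j$. Subtracting the equations (\ref{nd}) we obtain, for $x\ne0$,
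\[
\hat g^1(\partial_t-\dot\xi^1\cdot\nabla)w=\Delta w-\nabla\cdot(w\nabla\hat v^1)+f,
\]
where
\begin{align*}
f={}&-\nabla(\hat v^1-\hat v^2)\cdot\nabla\hat u^2+\hat g^1(\dot\xi^1-\dot\xi^2)\cdot\nabla\hat u^2+\hat g^1\hat u^2w\\
&-(\hat g^1-\hat g^2)\big[\widehat{\partial_tu^2}-\hat u^2(\hat u^2-\bar u)\big].
\end{align*}
We estimate the four terms with (\ref{n2}) and (\ref{d1})-(\ref{d4}). In the order in which they appear, their contributions to $\int|f|\omega$ are at most
\[
C\theta\,\Xi+C_\varrho t^{1/2}\Xi,\qquad C\theta\,\Xi,\qquad C\theta D,\qquad C\theta t^{-3/4}E .
\]
Since $(\partial_t-\dot\xi^1\cdot\nabla)\hat g^1=0$, Kato's inequality gives
\[
\frac d{dt}\int\hat g^1|w|\omega\le\int|w|\big(\Delta\omega+\nabla\hat v^1\cdot\nabla\omega-\hat g^1\dot\xi^1\cdot\nabla\omega\big)+\int|f|\omega .
\]
There is no contribution from the origin. Indeed, for $t$ bounded away from zero, a cutoff at radius $\delta$ produces an error $O(\delta^{1/4})$, by (\ref{n2}).

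In $B_{\varrho/2}$ we use (\ref{n1}), (\ref{d4}) and $\alpha^1\ge8\pi$. The bracket is at most
\[
\big(\tfrac14-2+C\theta\big)|x|^{-3/2}+C\theta t^{-1/2}|x|^{-1/2}\le-|x|^{-3/2}+C\theta|x|^{1/2}/t .
\]
In $B_\varrho\setminus B_{\varrho/2}$ it is at most $C_\varrho t^{-1/2}$. Summing over $j$ and adding (\ref{outer}), we find
\[
E'+D\le\big(C\theta+C_\varrho t^{1/4}\big)(D+E/t).
\]
Choose first $\theta$ and then $\tau$ so that the first factor on the right is at most $1/8$. Then $t^{-1/8}E$ is nonincreasing. By (\ref{apr}) it tends to zero as $t\to0$. Hence $E\equiv0$, and $\mu^1=\mu^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\mu^1$ be a limit as in Proposition \ref{lim}. It is a solution by Proposition \ref{ex}. Let $\mu^2$ be any solution. Since $S$ is closed and $S_0=\emptyset$, both are bounded for small times. They coincide there by the uniqueness of bounded solutions of (\ref{ks1})-(\ref{ks3}). By weak continuity, the largest interval starting at $0$ in which they coincide is closed. It has no finite endpoint, by Proposition \ref{uniq} and the positivity of $\mu^1$. This proves uniqueness, and with it the convergence of the whole family $u^\e$.

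The proofs of Propositions \ref{lim} and \ref{ex} are unchanged if the initial data of $u^\e$ depend on $\e$ and converge to $u_0$ weakly-$*$ in $L^\infty$. Given data $u_{0,n}\rightharpoonup u_0$, choose $\e_n\to0$ so that the regularized and the measure valued solutions with data $u_{0,n}$ are within $1/n$ of each other on $[0,n]$, in a metric for weak convergence. The former converge to $\mu$, and hence so do the latter.
\end{proof}

\section{The singular times. Separation of the two regularizations.}

\begin{proof}[Proof of Theorem \ref{T2}]
Fix $\theta$ and $\eta<1$ as in Proposition \ref{near}. Call a time regular if the description in Theorem \ref{T2} holds in a neighbourhood of it. By Propositions \ref{crit}, \ref{pers} and \ref{near}, every time is followed by an interval of regular times. Let $T_0=0$, and let $T_{i+1}$ be the first time after $T_i$ that is not regular.

Let $\mathcal A(t)$ be the total mass of the atoms. Let $\mathcal I(t)$ be twice the number of interior atoms plus the number of boundary atoms, so that $\mathcal I\le M/4\pi$. In $[T_i,T_{i+1})$ the function $\mathcal I$ is constant and $\mathcal A$ is nondecreasing.

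Suppose that $T=T_{i+1}$ is finite. The limit set of each curve $\xi_j$ as $t\uparrow T$ is a connected subset of $S_T$, and hence a point. By weak continuity, the mass at that point is at least the sum of the limit masses of the curves that arrive there. In particular $\mathcal A(T)\ge\mathcal A(T-)$.

Assume that $\mathcal A(T)-\mathcal A(T-)<\eta/4$. Then every atom of $\mu_T$ is the endpoint of a curve, so that $\mathcal I(T)\le\mathcal I(T-)$. Suppose that equality holds. Then each atom is the endpoint of exactly one curve, and no interior curve ends on $\partial\Omega$. Together with Proposition \ref{pers}, this shows that the hypotheses of Proposition \ref{near} hold around each atom in a two-sided neighbourhood of $T$. The masses are strictly above the threshold there by monotonicity. So $T$ is regular, a contradiction.

Thus at every finite $T_i$, $i\geq1$, either $\mathcal A$ jumps by at least $\eta/4$ or $\mathcal I$ decreases. The first alternative occurs at most $4M/\eta$ times. The second occurs at most $M/4\pi$ times between two consecutive occurrences of the first, or after the last one. This bounds $k$.

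Finally, there are no atoms before $T_1$, there is one at $T_1$, and $\mathcal A$ is nondecreasing. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Let $u^\e$ now denote the solution of (\ref{reg1}). Suppose that a subsequence converges to $\mu$ in an open interval $I\subset(T_1,\infty)$. We may assume that $I$ contains none of the $T_i$.

We use the following result of \cite[Sections 6 and 7]{LSV}. Along a further subsequence, $u^\e\to u$ locally uniformly away from the singular set, which here consists of the curves $\xi_j$, and
\[
f_\e(u^\e)\,dx\,dt\rightharpoonup\Big(u\,dx+\sum_j\beta_j(t)\delta_{\xi_j(t)}\Big)dt,\qquad0\le\beta_j\le\alpha_j .
\]
Away from the curves, $u$ therefore solves (\ref{ks1}) both with $v$ and with $v-\sum_j(\alpha_j-\beta_j)G(\cdot,\xi_j)$. Subtracting, we get for almost every $t\in I$
\[
\sum_j(\alpha_j-\beta_j)\int_\Omega u\,\nabla_xG(x,\xi_j)\cdot\nabla\psi\,dx=0
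\]
for every Neumann test function $\psi$ that vanishes near the atoms. Let $\psi=1$ outside balls about the atoms whose radii tend to zero. Since $u$ is continuous, we obtain $\sum_j(\alpha_j-\beta_j)u(\xi_j,t)=0$. As $u>0$, this gives $\beta_j=\alpha_j$. Since $f_\e(u^\e)\le u^\e$, it follows that $u^\e-f_\e(u^\e)\to0$ in $L^1(\Omega\times I)$.

Hence $u^\e$ satisfies (\ref{lip}) and, up to an error that tends to zero in $L^1(I)$, the weak formulation given by (\ref{flux}) with $a\equiv1$. Steps 2 and 3 of the proof of Proposition \ref{lim} apply with $\bar a=1$. They give $2-\alpha_j/4\pi=0$ in the charts, for almost every $t\in I$. But by Theorem \ref{T2} there is at least one atom, and its mass in a chart is larger than $8\pi$.
\end{proof}

\end{document}
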